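\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,dsfont,hyperref}
\usepackage[mathscr]{euscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}

\newcommand{\one}{\mathds{1}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\R}{\mathscr{R}}
\newcommand{\Dsf}{\mathsf{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
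\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\piA}{\pi^{\A}}
\newcommand{\piev}{\pi^{\mathrm{ev}}}

\title{Monoidal torsion models for chromatic $G$-spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact Lie group and $n\geq 1$. We show that at all large primes $p$, the homotopy category of $E(n)$-local genuine $G$-spectra with $p$-adic coefficients is algebraic as a \emph{tensor}-triangulated category. The model is the derived category of an abelian torsion model of finite injective dimension, whose tensor product is calculated on injective resolutions. After taking an ultraproduct over the primes, we obtain an equivalence of symmetric monoidal $\infty$-categories. The main tool is an action of field automorphisms of $\bC$ on $G$-spectra, whose weights replace the sparseness used in the non-equivariant theory.
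\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Balchin, Greenlees, Pol and Williamson \cite{BGPW,BGPW2} rebuild a tensor-triangulated category from its local torsion pieces. Their main topological examples are $E(n)$-local spectra and $G$-spectra. They point out two limitations of the method: it rarely leads to an abelian category, and it does not retain the tensor product. In this paper we overcome both, at large primes, for the category that combines the two examples. We allow every compact Lie group, every height and arbitrary isotropy.

\subsection{Overview}
Write $S_p$ for the $p$-complete sphere, and put
\[
\Lambda=L_nS_p,\qquad \C=\C_{n,p}(G)=\Mod_\Lambda(\Sp_G).
\]
This is the category of genuine $G$-spectra with $E(n)$-local geometric fixed points, with scalars extended from $\Z_{(p)}$ to $\Z_p$. An object $X$ has a \emph{torsion stalk} for each closed subgroup $H$ and each height $h\leq n$. It is the Borel $E(n)$-homology of the monochromatic layer $M_h\Phi^HX$, taken for a maximal torus of $N_G(H)/H$. These stalks and the operations between them determine a graded abelian category $\A=\A_{n,p}(G)$, which we call the \emph{abelian torsion model}. We write $d\A$ for its category of differential objects.

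The $p$-local integers show where a tensor product might come from. In the torsion model for $\Dsf(\Z_{(p)})$, the basic injective objects represent the modules $\Q$ and $\Z_p$. Both modules are flat. We prove that the injective objects of $\A$ are flat in a similar sense. They lie in a full subcategory $\A^\flat\subseteq\A$ with a symmetric monoidal structure, and this structure extends to $\Dsf(d\A)$ by injective resolution.

\subsection{The main theorems}
Our first result is proved below as Theorem~\ref{thm:main}.

\begin{thm*}
For every compact Lie group $G$ there is a constant $c(G)$ with the following property. If $n\geq1$ and $p>c(G)n^4$, then $\A_{n,p}(G)$ has finite injective dimension, and there is an equivalence of tensor-triangulated categories
\[
h\C_{n,p}(G)\simeq h\Dsf(d\A_{n,p}(G)).
\]
\end{thm*}

Even for the trivial group, such an equivalence cannot come from an equivalence of $\infty$-categories; see \cite{BSS}. The discrepancy disappears as $p$ grows. The following is Theorem~\ref{thm:ultra}.

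\begin{thm*}
For every compact Lie group $G$, every $n\geq 1$ and every non-principal ultrafilter $\mathcal U$ on the primes, there is an equivalence of symmetric monoidal stable $\infty$-categories
\[
\prod\nolimits_{\mathcal U}\C_{n,p}(G)\simeq\prod\nolimits_{\mathcal U}\Dsf(d\A_{n,p}(G)).
\]
\end{thm*}

We do not calculate $c(G)$, and our bounds on the prime and on the injective dimension are not sharp. The proof needs $p$-adic coefficients. These affect only the rational part of the category.

\subsection{Earlier work}
For the trivial group, algebraic models at large primes go back to Bousfield \cite{Bousfield} and Franke \cite{Franke}. They were established at all heights by Pstr\k{a}gowski \cite{Pst} and Patchkoria--Pstr\k{a}gowski \cite{PP}. Compatibility with the smash product is a separate problem \cite{BR}. It was solved in the limit by Barthel, Schlank and Stapleton \cite{BSS}, and at each large prime by Barkan \cite{Barkan}. Our two theorems are the equivariant counterparts of these last two results.

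Patchkoria--Roitzheim \cite{PR} and Patchkoria--Pstr\k{a}gowski \cite{PP} give models for finite groups of order prime to $p$. In that case the category splits over the conjugacy classes of subgroups. For a group of positive dimension there are infinitely many subgroups, and non-zero Tate constructions link them at every prime.

At height zero, abelian models are the subject of Greenlees' conjecture; see \cite{G99} for the circle and \cite{GS} for tori. Our category $\A$ follows the pattern of the rational torsion models of \cite{G99,GV} and \cite[\S9]{BGPW}.

\subsection{The method}
The non-equivariant proofs use the fact that $E(n)_*$ is concentrated in degrees divisible by $2p-2$. This is unavailable once $G$ contains a circle, because $E(n)^*(BS^1)$ has classes in every even degree. We use weights instead. The orbit category of $G$ has a model whose morphism spaces are complex varieties, so an automorphism of the field $\bC$ induces a symmetric monoidal automorphism $\psi$ of $\C$. We choose it so that it acts by $\omega^j$ on maps of degree $2j$ from a tensor product of injectives to an injective. Here $\omega\in\Z_p$ is a root of unity of large order. This gives formality in a long range of degrees, and a uniform nilpotence theorem shows that a bounded range suffices.

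The construction of Adams operations from field automorphisms is due to Sullivan \cite{Sullivan}. The principle that purity implies formality comes from \cite{DGMS}, and its form with torsion coefficients from Cirici--Horel \cite{CH}. The final comparison is a version of the deformation method of \cite{Pst,PP,Barkan}.

Section~\ref{sec:stalks} defines the model and proves nilpotence. Section~\ref{sec:finite} contains the group theory needed to choose $\psi$ for all subgroups at once. Sections~\ref{sec:galois} and~\ref{sec:purity} construct $\psi$ and calculate its weights. Section~\ref{sec:tensor} constructs the algebraic tensor product, and Section~\ref{sec:equiv} proves the theorems.

\subsection*{Conventions}
We use $\infty$-categories, enlarging the universe when necessary. We write $\map$ for mapping spectra and $[-,-]$ for homotopy classes. Subgroups are closed. A graded group is \emph{even} if it vanishes in odd degrees. We use the Wirthm\"uller and Adams isomorphisms from \cite{LMS}. The \emph{stable envelope} of a spectrally enriched category is the stable subcategory of its modules generated by the representable ones.

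\section{Torsion stalks}\label{sec:stalks}

\subsection{The stalks and their representing objects}
For $H\leq G$ put $W_H=N_G(H)/H$. Choose a maximal torus $T_H\leq W_H$, and let $\widetilde H\leq G$ be its preimage. Put
\[
w_H=|N_{W_H}(T_H)/T_H|=\chi(W_H/T_H).
\]
By tom Dieck's finiteness theorem \cite{tD}, the numbers $|\pi_0W_H|$ are bounded. Hence $w=\max_Hw_H$ is finite. We assume throughout that $p>\max(w,n+1)$.

Let $E=E(n)$ and $\widehat E_*=E_*\Lambda=E_*\otimes\Z_p$. For $0\leq h\leq n$ let $M_h$ be the fibre of $L_h\to L_{h-1}$, and put $J_h=\Sigma^hM_hE$. With $v_0=p$ we have
\[
\pi_*J_h=v_h^{-1}E_*/(v_0^\infty,\dots,v_{h-1}^\infty).
\]
Both $\pi_*J_h$ and $BP_*J_h$ are concentrated in degrees divisible by $2p-2$.

\begin{defn}
The \emph{torsion stalk} of $X\in\C$ at $(H,h)$ is the graded $\Z_p$-module
\[
F_{H,h}(X)=(J_h)_*\bigl((\Phi^HX)_{hT_H}\bigr).
\]
A map is a \emph{ghost} if it induces zero on every torsion stalk.
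\end{defn}

Let $B_h$ be the $\Lambda$-module representing $Z\mapsto\Hom_{\Z_p}((J_h)_0Z,\Q_p/\Z_p)$. It is a $BP$-module up to homotopy. Let $R_H\colon\Mod_\Lambda\to\C$ be right adjoint to $(\Phi^H-)_{hT_H}$, and put $a_{H,h}=R_HB_h$. Then
\begin{equation}\label{eq:rep}
[X,\Sigma^ta_{H,h}]=\Hom_{\Z_p}(F_{H,h}(X)_t,\Q_p/\Z_p).
\end{equation}
Let $\I_*\subseteq\C$ consist of the retracts of products of suspensions of the $a_{H,h}$. Define $\I\subseteq\I_*$ in the same way, using only even suspensions.

\subsection{The abelian torsion model}
Each $X$ has a map to an object of $\I_*$ through which all other such maps factor: take the product over all maps $X\to\Sigma^ta_{H,h}$. Applying this again to the cofibre shows that the functor $[X,-]$ on $h\I_*$ is finitely presented. It also shows that $h\I_*$ has weak cokernels.

\begin{defn}
The \emph{abelian torsion model} $\A=\A_{n,p}(G)$ is the opposite of the category of finitely presented additive functors $h\I_*\to\mathrm{Ab}$. We write $[1]$ for the shift induced by $\Sigma$, and $\piA\colon\C\to\A$ for the functor $X\mapsto[X,-]$.
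\end{defn}

This is the usual construction of a homology theory from an injective class; see \cite[\S\S2--3]{PP}. The category $\A$ is abelian and has enough injectives. The functor $\piA$ is homological and identifies $h\I_*$ with the injectives. We have $[X,I]=\Hom(\piA X,\piA I)$ for $I\in\I_*$, and $\piA f=0$ exactly when $f$ is a ghost. Successive cofibres of the maps above form \emph{Adams resolutions}. These give a natural spectral sequence for $[Y,X]_*$ with
\begin{equation}\label{eq:ASS}
E_2^{s,t}=\Ext^s_\A(\piA\Sigma^tY,\piA X),\qquad d_r\colon E_r^{s,t}\to E_r^{s+r,t+r-1}.
\end{equation}

\begin{rem}
Objects of $\A$ have stalks. If $M$ is the kernel of a map $I^0\to I^1$ of injectives, let $F_{H,h}(M)$ be the kernel of $F_{H,h}(I^0)\to F_{H,h}(I^1)$. Equation~\eqref{eq:rep} then holds in $\A$, so these functors are exact and jointly conservative.
\end{rem}

A \emph{differential object} is a pair $(M,d\colon M\to M[1])$ with $d^2=0$. Inverting homology isomorphisms gives a $\Z_p$-linear stable $\infty$-category $\Dsf(d\A)$. Maps into an injective with zero differential are calculated by the Hom complex, so $\Dsf(d\A)$ also has Adams resolutions; see \cite[\S7]{PP}.

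\subsection{Nilpotence}
Let $r$ be the rank of $G$, and put
\[
g=(n+1)^2(n^2+n+1)(r+1)(\dim G+1).
\]
It is important that $g$ does not depend on $p$.

\begin{prop}\label{prop:ghost}
Every composite of $g$ ghosts is null. In particular, $\piA X=0$ implies $X\simeq0$.
\end{prop}

We use the ghost lemma (compare \cite{Christensen}) in the following form. Suppose that a functor has a natural filtration with $c$ layers, and that each of $c$ composable maps becomes null under every layer. Then the functor sends their composite to a null map.

\begin{lem}\label{lem:local}
Let $W=W_H$ and $T=T_H$. In $\Fun(BW,\Mod_\Lambda)$, consider maps $f$ with $E_*(f_{hT})=0$. Every composite of $(n+1)(r+1)(n^2+n+1)$ such maps is null.
\end{lem}

\begin{proof}
The graded ring $\widehat E_*$ has global dimension $n$. Hence a composite of $n+1$ such maps is killed by $Y\mapsto E\otimes Y_{hT}$.

As a $T$-object, $Y$ is $(Y\otimes T_+)_{hT}$. The $T\times T$-space $T$ is a product of at most $r$ unit circles in characters. Use the cofibre sequences $S(z)_+\to S^0\to S^z$ and the Thom isomorphism. They give $E\otimes Y$ a natural $T$-equivariant filtration with at most $r+1$ layers, each a sum of suspensions of $E\otimes Y_{hT}$ with trivial action. A composite of $(n+1)(r+1)$ of our maps is therefore null in $\Fun(BT,\Mod_\Lambda)$ after tensoring with $E$.

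As $p>n+1$, the category of $E_*E$-comodules has injective dimension $n^2+n$ \cite[\S2]{Pst}. Let $\overline E$ be the fibre of $L_nS\to E$. The map $\overline E^{\otimes(n^2+n+1)}\to L_nS$ is a composite of $n^2+n+1$ maps which vanish in $E$-homology, so it is null. Thus the identity functor is a retract of a functor with the $n^2+n+1$ layers $\overline E^{\otimes j}\otimes E\otimes-$. This shows that the composite in the statement is null on restriction to $T$.

Finally, $\chi(W/T)$ is prime to $p$. The transfer therefore makes $Y$ a natural retract of the object coinduced from its restriction to $T$.
\end{proof}

Let $\F_\delta$ be the family of subgroups of dimension at most $\delta$. The identity functor of $\C$ has a filtration with the $(n+1)(\dim G+1)$ layers
\[
\Gamma_{h,\delta}X=M_hX\otimes\mathrm{cofib}\bigl((E\F_{\delta-1})_+\to(E\F_\delta)_+\bigr).
\]

\begin{lem}\label{lem:stratum}
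Let $f\colon X\to X'$ be a map between objects in the image of $\Gamma_{h,\delta}$. If $\Phi^Hf$ is null in $\Fun(BW_H,\Mod_\Lambda)$ for every $H$ of dimension $\delta$, then $f$ is null.
\end{lem}

\begin{proof}
Let $\rho^G_H$ be right adjoint to $\Phi^H\colon\C\to\Fun(BW_H,\Mod_\Lambda)$. Put $Y_H=L_{K(h)}\Phi^HX'$, and consider the unit map
\[
X'\longrightarrow Y=\prod_{(H),\ \dim H=\delta}\rho_H^GY_H,
\]
with fibre $Z$. Its composite with $f$ is null, so it suffices to prove that $[X,Z]=0$. The object $X$ is $L_{h-1}$-acyclic and $\F_\delta$-free. It is therefore enough to show that $M_{h'}\Phi^KZ\simeq0$ whenever $h'\geq h$ and $\dim K\leq\delta$. For $h'>h$ this holds because $X'$ and $Y$ are $L_h$-local.

Take $h'=h$. The restriction of $\rho^G_HY_H$ to $K$ is the product of the objects $\rho^K_{H'}Y_H$, over the $K$-conjugacy classes of conjugates $H'\leq K$ of $H$. This is adjoint to the decomposition of $\Phi^H(G_+\wedge_K-)$ over the $W_H$-orbits in $(G/K)^H$. Only finitely many factors occur in the restriction of $Y$, and none occur if $\dim K<\delta$. Every $H'$ which occurs has finite index in $K$.

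If $H'$ is not normal, its factor is induced from $N_K(H')$ and is killed by $\Phi^K$. If $H'$ is normal and proper, then $\Phi^K$ of its factor is a module over $(L_{K(h)}S)^{t(K/H')}$. This Tate spectrum is $K(h)$-acyclic \cite{GSad,HS}, so $M_h$ kills the module. The factor with $H'=K$ contributes $M_hY_K\simeq\Phi^KX'$. Thus the unit map becomes an equivalence under $M_h\Phi^K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ghost}]
Apply Lemma~\ref{lem:local} to the maps $M_h\Phi^Hf$, and then Lemma~\ref{lem:stratum}. A composite of $(n+1)(r+1)(n^2+n+1)$ ghosts is killed by every $\Gamma_{h,\delta}$. The ghost lemma completes the proof.
\end{proof}

\section{Two finiteness theorems for subgroups}\label{sec:finite}

A field automorphism permutes subgroups and components of fixed point sets. We need one power of it which fixes all these discrete data.

Bold letters denote complexifications. Conjugacy classes of subgroups of $G$ correspond to conjugacy classes of reductive subgroups of $\mathbf G$, and the inclusion $(G/L)^K\to(\mathbf G/\mathbf L)^{\mathbf K}$ is a homotopy equivalence \cite{Mostow}.

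\begin{prop}\label{prop:finite}
There are an integer $b$ and a model of $\mathbf G$ over a number field $k_0$, with a split maximal torus, such that:
\begin{itemize}
\item[(a)] for all $K,L\leq G$, the group $W_K$ has at most $b$ orbits on $(G/L)^K$;
\item[(b)] each orbit of $\Aut(\bC/k_0)$ on the conjugacy classes of reductive subgroups of $\mathbf G$ has at most $b$ elements.
\end{itemize}
\end{prop}

Fix an embedding $G\leq U(q)$. In this section, \emph{bounded} means bounded in terms of $q$.

\begin{lem}\label{lem:jordan}
Each $K\leq U(q)$ has a normal subgroup $K_1=SA$ of bounded index, where $S=[K^0,K^0]$ and $A$ is an abelian normal subgroup centralizing $S$. If $K\leq G$, we may take $A$ to lie in a torus of $Z_G(S)$.
\end{lem}

\begin{proof}
Put $Z=Z_K(S)$. The group $K/SZ$ embeds in $\mathrm{Out}(S)$, whose order is bounded. Since $Z^0$ is a torus, $Z$ is a Hausdorff limit of finite subgroups. Jordan's theorem then gives an abelian subgroup of bounded index in $Z$. So for a suitable bounded $j$, the closed subgroup $A$ generated by the $j$th powers in $Z$ is abelian. Its index is bounded, because an abelian subgroup of $U(q)$ is topologically generated by $q$ elements.

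An abelian subgroup of a compact Lie group normalizes a maximal torus \cite{BS}. The last assertion follows on multiplying $j$ by the order of the Weyl group of $Z_G(S)$. These orders are bounded for our fixed $G$, since there are only finitely many conjugacy classes of $S$; from now on we allow bounds to depend on $G$.
\end{proof}

\begin{lem}\label{lem:H1}
Let a finite group $\pi$ of bounded order act on a subquotient $\Gamma$ of $U(q)$. Then the non-abelian cohomology set $H^1(\pi;\Gamma)$ has bounded cardinality.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:jordan}, $\Gamma$ has a characteristic series with four factors. They are a connected semisimple group, a torus, a finite abelian group with boundedly many generators, and a group of bounded order. By the twisting sequence \cite[I.5.5]{Serre}, it suffices to treat each factor with an arbitrary action.

The last factor is clear. For the two abelian factors, $H^1$ has boundedly many generators and is killed by $|\pi|$. For the semisimple factor there are only finitely many groups and actions up to isomorphism. Each has finite $H^1$, because the homomorphisms from $\pi$ to a compact Lie group form finitely many conjugacy classes.
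\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
For (a), it suffices to bound the number of $L$-conjugacy classes of homomorphisms $\varphi\colon K\to L$ for which $\varphi^*\bC^q$ is a given representation. Choose $L_1=SA$ as in Lemma~\ref{lem:jordan}. The same lemma shows that $K$ has boundedly many topological generators. We may therefore fix the composite $K\to L/L_1$. Let $K'$ be its kernel.

Decompose $\bC^q=\bigoplus V_i$ into irreducible representations of $L_1$. There are boundedly many possibilities for the $K'$-representations $\varphi^*V_i$, so we may fix them too. The restrictions $\varphi|_{K'}$ are now conjugate in $U=\prod U(V_i)$. By Schur's lemma, $L_1$ lies in $L^+=S\cdot Z(U)$. Only finitely many pairs $(U,L^+)$ occur, up to isomorphism.

Nearby homomorphisms of compact Lie groups are conjugate. Hence the number of $L^+$-conjugacy classes of these restrictions is at most the number of components of $(U/L^+)^{\varphi K'}$. Embed $U/L^+$ as an orbit in a real representation. It is a real algebraic set, and its fixed point sets are linear sections of it. The number of components of such a section is bounded in terms of the dimension and the degrees of the equations \cite{Milnor}. Since $L^+$-conjugacy is the same as $S$-conjugacy, we may fix $\varphi|_{K'}$.

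Given two remaining homomorphisms, the function $\varphi'\varphi^{-1}$ is a cocycle on $K/K'$ with values in $Z_{L_1}(\varphi K')$. Cohomologous cocycles give conjugate homomorphisms. Lemma~\ref{lem:H1} proves (a).

For (b), choose representatives $S$ of the finitely many conjugacy classes of connected semisimple subgroups, including the trivial one. Choose maximal tori of their centralizers. These groups can be defined together over a number field $k_0$, which we enlarge to split the tori. After conjugation, any $K$ has a normal subgroup $K_1=SA$ of bounded index, with $A$ in the chosen torus. Every closed subgroup of a split torus is defined over $k_0$, so $\mathbf K_1$ is too.

The Galois conjugates of $\mathbf K$ thus correspond to finite subgroups of bounded order in $\mathbf W_{K_1}$. These can be conjugated into $W_{K_1}$. Lemma~\ref{lem:H1}, with trivial action, bounds the number of their conjugacy classes.
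\end{proof}

\section{The Galois action}\label{sec:galois}

\subsection{Choosing the field automorphism}
For a complex variety $X$, put $\Lambda[X]=\Lambda\otimes\Sigma^\infty_+X(\bC)$. The $p$-profinite completion of $X(\bC)$ agrees with that of the \'etale homotopy type of $X$ \cite{AM}. On finite complexes, $S_p\otimes\Sigma^\infty_+-$ factors symmetric monoidally through this completion. Consequently $\Lambda[-]$ is also functorial for isomorphisms which are semilinear over an automorphism $\sigma$ of $\bC$, compatibly with products. The same holds for homotopy orbits under algebraic groups, by the bar construction. On $B\mathbb G_m$, the action of $\sigma$ is the self-map of $K(\Z_p,2)$ given by the cyclotomic character \cite{Sullivan}.

Assume that $p$ is unramified in $k_0$. Choose $\sigma_0\in\Aut(\bC/k_0)$ whose $p$-adic cyclotomic character is a primitive $(p-1)$st root of unity. By Proposition~\ref{prop:finite}(b), $\sigma_1=\sigma_0^{b!}$ fixes every conjugacy class of reductive subgroups.

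For each $K$, choose $g_K\in\mathbf G$ such that $s_K=g_K\sigma_1(-)g_K^{-1}$ preserves $\mathbf K$. By conjugacy of maximal tori, we can arrange that it also preserves $\widetilde{\mathbf K}$ and a maximal torus $\mathbf T'$ of $\widetilde{\mathbf K}$. Conjugate $\mathbf T'$ into the split maximal torus of $\mathbf G$. Then $s_K$ acts on its characters through an element of the Weyl group of $G$. It follows that $s_K^{w!}$ fixes every character of $\mathbf T_K$.

We put
\[
\nu=(b!\,w!)^2,\qquad\sigma=\sigma_0^\nu,
\]
and replace each $s_K$ by its corresponding power. The spare factor $b!\,w!$ will be used in Lemma~\ref{lem:thom}. Let $\omega\in\Z_p$ be the scalar by which $\sigma$ acts on $H_2(B\mathbb G_m;\Z_p)$. It is a root of unity, whose order $e$ divides $p-1$ and satisfies
\begin{equation}\label{eq:e}
e\geq(p-1)/\nu.
\end{equation}
Note that $\omega^j-1$ is a unit unless $e$ divides $j$. We call a graded module with an automorphism \emph{pure} if it is even and the automorphism is multiplication by $\omega^j$ in degree $2j$.

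\subsection{The action on $G$-spectra}

\begin{prop}\label{prop:psi}
The automorphism $\sigma$ induces $\Lambda$-linear symmetric monoidal autoequivalences $\psi$ of $\C$ and of each $\Fun(BT_K,\Mod_\Lambda)$. The symmetric monoidal functors $\Phi^K$ commute with them.
\end{prop}

\begin{proof}
Let $\cO$ be the category whose objects are the reductive subgroups of $\mathbf G$, with morphism varieties $(\mathbf G/\mathbf L)^{\mathbf K}$. Its complex points model the orbit category of $G$. Let $\cO^\times$ be obtained by freely adjoining finite products. Its morphism objects are finite disjoint unions of products of those of $\cO$, so it is a symmetric monoidal category enriched in varieties.

The automorphism $\sigma$ acts semilinearly on $\cO^\times$. It therefore acts on the symmetric monoidal $\Lambda$-linear category $\Lambda[\cO^\times]$, and on its modules under Day convolution. These modules are the presheaves of $\Lambda$-modules on $\cO^\times(\bC)$. Since $\cO^\times$ is cartesian, Day convolution is the pointwise tensor product. Restriction to $\cO(\bC)$ is a symmetric monoidal localization with invariant kernel. So $\sigma$ acts on presheaves on the orbit category.

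Let $U$ be a representation of $\mathbf G$ defined over $k_0$. The presheaf $S^U$ is the cofibre of the map induced by $U\setminus0\to U$, so it is fixed by $\sigma$. Every representation is a summand of such a $U$. The category $\C$ is obtained from the presheaf category by universally inverting these spheres; see \cite{Robalo} and \cite[Appendix C]{GM}. Hence the action extends to $\C$.

The same construction applies to the one-object category $B\mathbf T_K$ and its semilinear automorphism $s_K$. The element $g_K$ makes the inclusion $B\mathbf T_K\to\cO$ equivariant. Restriction along this inclusion is symmetric monoidal and inverts the spheres. Its extension to $\C$ is $\Phi^K$.
\end{proof}

Let $\D$ be the category of pairs $(X,\theta\colon\psi X\simeq X)$ with $X\in\C$. It is stable and symmetric monoidal. For objects of $\D$, there is an action $f\mapsto\theta'\psi(f)\theta^{-1}$ on $\map_\C(X,X')$, which we again call $\psi$. We have a fibre sequence
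\begin{equation}\label{eq:fib}
\map_\D(X,X')\to\map_\C(X,X')\xrightarrow{\psi-1}\map_\C(X,X').
\end{equation}
Put $\one(j)=(\one,\omega^j)$ and $\bL=\Sigma^2\one(1)$.

The automorphism of $\Fun(BT_K,\Mod_\Lambda)$ commutes with the trivial action functor, and hence with homotopy orbits. Thus $\psi$ acts on $F_{K,h}(X)$ for $X\in\D$. By adjunction, $R_K$ lifts to a functor with values in $\D$. We regard $a_{K,h}$ as an object of $\D$ in this way. Its $BP$-module structure and the isomorphism \eqref{eq:rep} are then equivariant.

\subsection{Thom spectra}
A \emph{test object} is an object
\[
P=\Lambda\otimes S^{-U}\otimes(G_+\wedge_{\widetilde H}S^{U'}),
\]
where $U$ is a representation of $\mathbf G$ over $k_0$ and $U'$ is a complex representation of $T_H$. Since $s_H$ fixes the characters of $\mathbf T_H$, it gives a semilinear automorphism of the vector bundle $\mathbf G\times_{\widetilde{\mathbf H}}U'$. This makes $P$ an object of $\D$. The unit is a test object.

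\begin{lem}\label{lem:thom}
Let $K\leq G$ and $0\leq h\leq n$.
\begin{itemize}
\item[(a)] Let $L\leq G$, and let $V$ be a complex representation of $L$. Then $F_{K,h}(\Lambda\otimes G_+\wedge_LS^{-V})$ is a retract of a sum of even suspensions of $(J_h)_*\Lambda$.
\item[(b)] If $P$ is a test object, then $F_{K,h}(P)$ is pure.
\end{itemize}
\end{lem}

\begin{proof}
Write $W=W_K$, $T=T_K$ and $J_*(-)=(J_h\otimes\Lambda)_*(-)$. In both cases, the stalk is the $J$-homology of the Thom spectrum of a virtual complex bundle over
\[
\mathcal X=((G/L)^K)_{hT}\simeq\coprod_i(T\backslash W)_{h\Gamma_i}.
\]
Here the $W/\Gamma_i$ are the $W$-orbits in $(G/L)^K$, and $L=\widetilde H$ in (b).

The formal group law of $E$ is $p$-typical, so $[\omega](x)=\omega x$. Hence $J_*(BT)$ is pure. The same identity and the splitting principle show that the universal Thom class of rank $u$ is an eigenvector with eigenvalue $\omega^u$. The Thom isomorphism of a bundle with a semilinear automorphism therefore preserves purity. This includes the isomorphism which removes $S^{-U^K}$. It remains to prove both assertions for $J_*(\mathcal X)$.

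Fix $\Gamma=\Gamma_i$, and let $A\leq\Gamma$ be a maximal $p$-toral subgroup. As $\chi(\Gamma/A)$ is prime to $p$, the transfer shows that
\begin{equation}\label{eq:tr}
J_*((T\backslash W)_{hA})\to J_*((T\backslash W)_{h\Gamma})
\end{equation}
is split surjective. The space $W/N_W(T)$ has Euler characteristic one, so it has an $A$-fixed point. Since $p\nmid w_K$, it follows that $A$ lies in a maximal torus $T'$ of $W$.

For $m\neq0$, the series $[m](x)$ is a unit times a Weierstrass polynomial over the completion of $v_h^{-1}\widehat E_*$ at $(v_0,\dots,v_{h-1})$. So it acts surjectively on $J_*(BS^1)$, with kernel a finite sum of even suspensions of $J_*$. Choose coordinates on $T'$ in which $A$ is a product of circles and cyclic groups. The Gysin sequences show that $J_*(BA)$ is a sum of even suspensions of $J_*$, and that it injects into $J_*(BT')$.

The Bruhat decomposition filters $T\backslash W$ by $T'$-subspaces, with quotients the spheres of sums of non-trivial characters. As $E^*(BT')$ is even, the Borel $T'$-object $E\otimes(T\backslash W)_+$ is a sum of even suspensions of $E$. Together with \eqref{eq:tr}, this proves (a). It also shows that the first of the maps
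\begin{equation}\label{eq:zig}
J_*((T\backslash W)_{hA})\longrightarrow J_*((T\backslash W)_{hT'})\longleftarrow\bigoplus_{(T\backslash W)^{T'}}J_*(BT')
\end{equation}
is injective. The second is surjective, because on each Bruhat layer it is multiplication by a product of Euler classes of non-trivial characters.

For (b), the automorphism of $\mathcal X$ is $s^{b!\,w!}$, for a semilinear automorphism $s$ which already fixes the characters of $\mathbf T$. By Proposition~\ref{prop:finite}(a), $s^{b!}$ preserves each orbit $\mathbf W/\boldsymbol\Gamma$. It lifts to a semilinear automorphism $x\mapsto s^{b!}(x)y$ of $\mathbf W$, for some $y\in\mathbf W$. This lift is compatible with an automorphism $s'$ of the right-hand copy of $\mathbf W$ which preserves $\boldsymbol\Gamma$.

Maximal $p$-toral subgroups are conjugate. Multiplying $y$ by an element of $\boldsymbol\Gamma$, we may thus assume that $s'$ preserves $\mathbf A$. Multiplying it by an element of the identity component of $Z_{\mathbf W}(\mathbf A)$, we may also assume that $s'$ preserves $\mathbf T'$. The first change does not affect the map induced on the target of \eqref{eq:tr}, and the second does not affect the map induced on its source. The maps \eqref{eq:tr} and \eqref{eq:zig} are now equivariant.

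After raising to the power $w!$, each of the $w_K$ points of $(T\backslash W)^{T'}$ is fixed. At such a point, conjugation identifies $\mathbf T'$ equivariantly with $\mathbf T$. So the right-hand term of \eqref{eq:zig} is pure. Purity passes to submodules and quotients, which proves (b).
\end{proof}

\section{Purity and flatness}\label{sec:purity}

\begin{defn}
An object $X\in\D$ is \emph{pure} if all its torsion stalks are pure. It is \emph{flat} if every $E_*\Phi^HX$ is even and flat over $\widehat E_*$. Let $\cP\subseteq\D$ be the full subcategory of pure flat objects.
\end{defn}

A $BP_*$-module is \emph{Landweber exact} if each $v_i$ acts injectively on its quotient by $(v_0,\dots,v_{i-1})$. Let $Z$ be a $BP$-module up to homotopy with Landweber exact homotopy groups. Landweber's theorem \cite{Landweber} gives
\begin{equation}\label{eq:LEFT}
\pi_*Z\otimes_{BP_*}BP_*Z'\cong\pi_*(Z\otimes Z')
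\end{equation}
for every spectrum $Z'$, and shows that $E_*Z$ is flat over $E_*$. If $Z$ is a $\Lambda$-module, then $E_*Z$ is also flat over $\widehat E_*$. Indeed it is torsion free, its reduction is flat over $\widehat E_*/p=E_*/p$, and it becomes free after inverting $p$.

\subsection{The injective objects}

\begin{prop}\label{prop:inj}
Every object of $\I$ lifts to an object of $\cP$.
\end{prop}

\begin{proof}
Let $Y\in\D$ be a product of objects $\bL^j\otimes a_{K,h'}$. The $\Q_p/\Z_p$-dual of $(J_{h'})_*\Lambda$ is even and Landweber exact. These two properties pass to products and retracts. By \eqref{eq:rep} and Lemma~\ref{lem:thom}(a), they hold for $\pi_*^L(Y\otimes S^V)$, for every subgroup $L$ and every complex representation $V$ of $L$. Taking a colimit over $V$, they hold for $\pi_*\Phi^LY$. So $Y$ is flat.

Now apply \eqref{eq:LEFT} with $Z'=J_h$. Using Lemma~\ref{lem:thom}(b), the sparseness of $BP_*J_h$ and the equation $\omega^{p-1}=1$, we obtain:
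\begin{itemize}
\item[(i)] $\pi^L_*(Y\otimes J_h\otimes S^V)$ is even for all $L$ and $V$;
\item[(ii)] $[P,Y\otimes J_h]_*$ is pure for every test object $P$.
\end{itemize}

We claim that $F_{H,h}(Y)$ is even, and that it is the union of the images of groups as in (ii), under maps which are natural in $Y\in\C$. Put $L=\widetilde H$, and let $z_1,\dots,z_l$ be a basis for the characters of $T_H$. For $m\geq1$ put $Z_j=\prod_{i\leq j}S(mz_i)$. The Adams isomorphism gives
\[
F_{H,h}(Y)_t=\operatorname*{colim}_{m,\,U}\ \pi^L_{t+l}\bigl(Y\otimes J_h\otimes S^{U-U^H}\otimes(Z_l)_+\bigr),
\]
where $U$ runs through the representations of $\mathbf G$ over $k_0$.

The orbit space of $Z_j$ is a product of complex projective spaces. Hence $Z_j$ is built from cells $L/L_j\times D^{2i}$, where $L/L_j$ is a torus of rank $j$. By (i) and the Wirthm\"uller isomorphism, $\pi^L_*(Y\otimes J_h\otimes S^V\otimes(Z_j)_+)$ lies in degrees congruent to $j$ modulo $2$. Taking $j=l$ proves evenness. By parity, the connecting map of the cofibre sequence
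\[
(Z_j)_+\to(Z_{j-1})_+\to(Z_{j-1})_+\wedge S^{mz_j}
\]
is surjective on these groups. So each term of the colimit is a natural quotient of
\[
\pi^L_{t+2l}\bigl(Y\otimes J_h\otimes S^{U-U^H+m(z_1+\dots+z_l)}\bigr).
\]
For large $U$ we can write $U^H=U'\oplus m(z_1+\dots+z_l)$. The displayed group is then $[P,Y\otimes J_h]_{t+2l}$, for the test object determined by $U$, $H$ and $U'$. This proves the claim.

Let $Y'$ be another such product, and let $f\colon Y\to Y'$ be a map in $\C$. By (ii), $\psi$ acts by the same scalars on $[P,Y\otimes J_h]_*$ and on $[P,Y'\otimes J_h]_*$. Hence $f$ and $\psi f$ induce the same map between these groups. By the claim, $\psi f-f$ is a ghost. Its target is injective, so $\psi f=f$. Taking $Y'=\bL^j\otimes a_{H,h}$ in \eqref{eq:rep} shows that $Y$ is pure.

In particular, every idempotent of $Y$ is fixed by $\psi$. So each retract of $Y$ inherits a pure flat lift.
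\end{proof}

From now on we regard objects of $\I$ as objects of $\cP$. By \eqref{eq:rep}, if $X$ is pure and $I\in\I$, then
\begin{equation}\label{eq:pure}
\pi_*\map_\C(X,I)\ \text{is pure.}
\end{equation}
In particular, the pure lift of $I$ is unique up to equivalence, and $\bL\otimes I$ is the lift of $\Sigma^2I$. There are no maps of odd degree between objects of $\I$. Hence $\A$ is the product of an even and an odd part, whose injectives come from $\I$ and $\Sigma\I$ respectively. We write $\piev X$ for the even part of $\piA X$.

\subsection{Tensor products}

\begin{prop}\label{prop:tensor}
The subcategory $\cP$ contains $\one$ and $\bL^{\pm1}$, and is closed under tensor products.
\end{prop}

\begin{proof}
The unit is a test object, and tensoring with $\bL^{\pm1}$ preserves purity and flatness.

Let $X,X'\in\cP$. Put $Z=\Phi^HX$, $Z'=\Phi^HX'$ and $T=T_H$. The K\"unneth theorem shows that $X\otimes X'$ is flat and that $(J_h)_*(Z\otimes_\Lambda Z')$ is even. Consider the $\psi$-equivariant map
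\[
F_{H,h}(X\otimes X')=(J_h)_*\bigl((Z\otimes_\Lambda Z')_{hT}\bigr)\longrightarrow(J_h)_*(Z_{hT}\otimes_\Lambda Z'_{hT})
\]
induced by the diagonal of $T$. The homotopy orbit spectral sequences of both sides collapse, by evenness. The map $H_*(BT;\Z)\to H_*(BT\times BT;\Z)$ is split injective, so the displayed map is injective.

For the same reason of parity, $E_*(Z'_{hT})$ has an exhaustive filtration by sums of even suspensions of $E_*Z'$. It is therefore flat, and the target above is
\[
F_{H,h}(X)\otimes_{\widehat E_*}E_*(Z'_{hT}).
\]
The first factor is pure. The second is torsion free, so it embeds in $F_{H,0}(X')$ and is pure as well. Hence $X\otimes X'$ is pure.
\end{proof}

\section{The algebraic tensor product}\label{sec:tensor}

For the rest of the paper we make the following assumption.

\begin{hyp}\label{hyp}
The prime $p$ is unramified in $k_0$, we have $p>\max(w,n+1)$, and $e\geq25g$.
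\end{hyp}

By \eqref{eq:e} and the formula for $g$, there is a constant $c(G)$ such that this holds whenever $p>c(G)n^4$.

\subsection{Injective dimension}
For $X\in\D$, the action of $\psi$ on $[X,I]$ is natural in $I\in h\I$, by \eqref{eq:pure}. It thus defines an automorphism of $\piev X$. We say that a subquotient of $\piev X$ has \emph{weight} $j$ if this automorphism is $\omega^j$ on it. If $X$ is pure and $t$ is even, then $\piev\Sigma^tX$ has weight $t/2$.

Let $C=(C^0\to\dots\to C^\ell)$ be a cochain complex in $h\cP$. A \emph{totalization} of $C$ is a finite tower in $\D$ with layers $\Sigma^{-s}C^s$ and with the differentials as consecutive attaching maps. The obstructions to its existence are Toda brackets in the groups $\pi_i\map_\D(C^s,C^{s+i+2})$ with $0<i\leq\ell-2$.

\begin{lem}\label{lem:tot}
Let $X$ be a totalization of $C$, where $\ell\leq g+1$. Then $\piev\Sigma^tX$ has a finite filtration with quotients $H^s(\piA C)[t-s]$, of weight $(t-s)/2$, for those $s$ with $t-s$ even. In particular, $\piA C$ is exact if and only if $X\simeq0$.
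\end{lem}

\begin{proof}
These objects form the $E_2$-page of the spectral sequence of the tower. For even $r$, the differential $d_r$ vanishes by parity. For odd $r$ with $3\leq r\leq\ell$, its source and target have weights differing by $(r-1)/2<e$, so it vanishes too. The last assertion follows from Proposition~\ref{prop:ghost}.
\end{proof}

\begin{thm}\label{thm:dim}
The injective dimension of $\A$ is less than $g$.
\end{thm}

\begin{proof}
It suffices to prove that $\Ext^g_\A(N,M)=0$ for even objects $M$ and $N$. Let $\ell\in\{g,g+1\}$ be odd. Take the terms $I^0\to\dots\to I^\ell$ of an injective resolution of $M$. By \eqref{eq:fib} and \eqref{eq:pure}, we have $\pi_i\map_\D(I,I')=0$ for $0<i<2e-1$. So this complex has a totalization $X$.

The cohomology of the complex lies in degrees $0$ and $\ell$. By Lemma~\ref{lem:tot}, $\piev\Sigma^tX=M[t]$ has weight $t/2$ for even $t$, while $\piev\Sigma^tX$ has weight $(t-\ell)/2$ for odd $t$. Construct $Y$ from $N$ in the same way.

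Since $\psi$ preserves $\I$, it acts on the Adams spectral sequence \eqref{eq:ASS}. We have
\[
E_2^{s,t}=\Ext^s(\piev\Sigma^tY,\piev X)\oplus\Ext^s(\piev\Sigma^{t+1}Y,\piev\Sigma X).
\]
For even $t$, the action is by $\omega^{t/2}$. For odd $t$, it is by $\omega^{(t-\ell)/2}$ on one summand and by $\omega^{(t+\ell)/2}$ on the other. Thus $\psi-1$ is zero on $E_2^{s,0}$, and is invertible on $E_2^{s,t}$ for $0<|t|<g$. Hence no non-zero $d_r$ with $2\leq r\leq g$ enters or leaves $E_r^{g,0}$.

The maps in an Adams tower are ghosts. By Proposition~\ref{prop:ghost}, we have $E_{g+1}=E_\infty$, and this vanishes in filtrations $s\geq g$. Therefore $E_2^{g,0}=0$. This group contains $\Ext^g(N,M)$.
\end{proof}

\subsection{Flat objects of the torsion model}
Put
\[
m=2e-g-1\geq48g+1.
\]

\begin{lem}\label{lem:discrete}
For $P,P'\in\cP$ we have $\pi_0\map_\D(P,P')=\Hom_\A(\piA P,\piA P')$, and $\pi_i\map_\D(P,P')=0$ for $0<i\leq m$.
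\end{lem}

\begin{proof}
The spectral sequence \eqref{eq:ASS} for $P$ and $P'$ is concentrated in even $t$ and in $0\leq s<g$, and $\psi$ acts on it by $\omega^{t/2}$. So it collapses. The group $\pi_i\map_\C(P,P')$ has a finite filtration with quotients $E_2^{s,i+s}$. Hence $\psi-1$ is invertible on it for $0<i\leq m+1$. For $i=0$, the kernel of $\psi-1$ maps isomorphically to $E_2^{0,0}$. Now use \eqref{eq:fib}.
\end{proof}

\begin{defn}
Let $\A^\flat\subseteq\A$ be the essential image of the fully faithful functor $\piA\colon h\cP\to\A$. We give it the symmetric monoidal structure supplied by Proposition~\ref{prop:tensor}.
\end{defn}

Thus $\A^\flat$ is an ordinary additive symmetric monoidal category which contains the even injectives. The shift $[2]$ is tensor product with the invertible object $\piA\bL$, whose symmetry is the identity. Regard the objects of $\A^\flat$ as differential objects with zero differential. They span a symmetric monoidal dg category $\A^\flat_{\mathrm{dg}}$ with Hom complexes
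\[
\bigoplus_{j\in\Z}\Sigma^{2j}\Hom_\A(M[2j],M').
\]
Its stable envelope $\K^{\mathrm{alg}}$ is a $\Z_p$-linear symmetric monoidal stable $\infty$-category.

\begin{thm}\label{thm:algtensor}
The functor $\K^{\mathrm{alg}}\to\Dsf(d\A)$ is a Verdier quotient by a tensor ideal. Consequently $\Dsf(d\A)$ has a unique $\Z_p$-linear symmetric monoidal structure making this functor symmetric monoidal.
\end{thm}

\begin{proof}
The functor is fully faithful on the stable envelope of the even injectives. It maps that envelope onto $\Dsf(d\A)$, since Adams resolutions terminate by Theorem~\ref{thm:dim}.

For $M\in\A^\flat$, take an exact complex $C=(M\to I^0\to\dots\to I^{g-1})$ with each $I^s$ an even injective. Let $\mathscr N\subseteq\K^{\mathrm{alg}}$ be the stable subcategory generated by the total objects of these complexes. There are no non-zero maps from $\mathscr N$ to suspensions of injectives. Together, $\mathscr N$ and the injectives generate $\K^{\mathrm{alg}}$. So we have a semi-orthogonal decomposition, the kernel of our functor is $\mathscr N$, and $\K^{\mathrm{alg}}/\mathscr N\simeq\Dsf(d\A)$.

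It remains to show that $P\otimes C$ is exact for $P\in h\cP$. By Lemma~\ref{lem:discrete}, $C$ has a totalization $X$ in $\D$, and $X\simeq0$ by Lemma~\ref{lem:tot}. Then $P\otimes X\simeq0$ is a totalization of $P\otimes C$. By Lemma~\ref{lem:tot} again, this complex is exact.
\end{proof}

\section{The equivalences}\label{sec:equiv}

\begin{thm}\label{thm:main}
Under Hypothesis~\ref{hyp}, and in particular if $p>c(G)n^4$, there is an equivalence of tensor-triangulated categories $h\C\simeq h\Dsf(d\A)$.
\end{thm}

We construct a category $\K$ with symmetric monoidal functors to both sides, and show that each side can be recovered from $\K$ by the same procedure. The proof has four steps.

\subsection*{Step 1: a common source}
The higher homotopy groups of the spectrum of units of $S_p$ are $p$-local. So the roots of unity of order prime to $p$ lift coherently to that spectrum. Hence $j\mapsto\one(j)$ is a symmetric monoidal functor $\Z\to\D$, whose composite with $\D\to\C$ is trivial. It enriches $\D$ symmetric monoidally in graded spectra, with $j$th component
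\[
\map_\D(\one(j)\otimes X,X')=\Sigma^{2j}\map_\D(\bL^j\otimes X,X').
\]

Give graded spectra the $t$-structure in which an object is connective if its $j$th component is $2j$-connective. This is compatible with the tensor product. Its heart is the symmetric monoidal category of evenly graded abelian groups.

Restrict the enrichment to $\cP$, take connective covers, discard the components with $j<0$, and add up the rest. These operations are lax symmetric monoidal. They produce a symmetric monoidal spectral category $\R$, with the same objects as $\cP$ and with
\[
\R(P,P')=\bigoplus_{j\geq0}\Sigma^{2j}\tau_{\geq0}\map_\D(\bL^j\otimes P,P').
\]
Forgetting the $\psi$-structure gives a symmetric monoidal functor $\R\to\C$. Passing to the heart gives a symmetric monoidal functor $\R\to\A^\flat_{\mathrm{dg}}$, by Lemma~\ref{lem:discrete}. Let $\K$ be the stable envelope of $\R$. Using Theorem~\ref{thm:algtensor}, we obtain exact symmetric monoidal \emph{realization functors}
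\[
\C\xleftarrow{\ |-|_{\mathrm{top}}\ }\K\xrightarrow{\ |-|_{\mathrm{alg}}\ }\Dsf(d\A).
\]
We write $|-|$ for either of them.

Put $\Theta=\Sigma^2\bL^{-1}$, with the suspension formed in $\K$. The identity of $\one$, placed in the component $j=1$, defines a map $\beta\colon\Theta\to\one$. Both realizations send $\beta$ to an equivalence. We use it to identify $|\Theta^c\otimes M|$ with $|M|$.

\subsection*{Step 2: objects and maps in a range}
Let $P\in\cP$ and $I\in\I$. By Lemma~\ref{lem:discrete}, the map $\R(P,I)\to\map(|P|,|I|)$ is an isomorphism on $\pi_i$ for $-1\leq i\leq m$. Indeed, both groups are $\Hom_\A((\piA P)[i],\piA I)$. As the source is connective,
\begin{equation}\label{eq:range}
\text{the cofibre of this map has no homotopy in degrees }-1,\dots,m.
\end{equation}

Say that $M\in\K$ has \emph{amplitude at most $a$} if it is a finite iterated extension of objects $\Sigma^sP$ with $P\in\cP$ and $|s|\leq a$. Let $\K_a(\I)$ consist of those objects for which the $P$ can be taken in $\I$.

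\begin{lem}\label{lem:maps}
Let $M$ have amplitude at most $a'$, let $N\in\K_{a''}(\I)$, and put $a=a'+a''$. If $a\leq2c\leq m-a-1$, then each realization gives a bijection
\[
[\Theta^c\otimes M,N]\longrightarrow[\,|M|,|N|\,].
\]
\end{lem}

\begin{proof}
We have $\map_\K(\Theta^c\otimes\Sigma^sP,\Sigma^{s'}I)=\Sigma^{s'-s-2c}\R(\bL^{-c}\otimes P,I)$. By \eqref{eq:range} and induction over extensions, the cofibre of the map of mapping spectra has no homotopy in degrees $a-2c-1,\dots,m-a-2c$. This interval contains $0$ and $1$.
\end{proof}

\begin{lem}\label{lem:objects}
Every object of $\C$ or of $\Dsf(d\A)$ is the realization of an object of $\K_g(\I)$.
\end{lem}

\begin{proof}
Suppose that the homology of $X$ has injective dimension at most $k$. By Theorem~\ref{thm:dim} we may take $k<g$. We show by induction that $X\simeq|N|$, where $N$ is an iterated extension of objects $\Sigma^{-s}I$ with $I\in\I$ and $0\leq s\leq k+1$.

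If $k=0$, then $X\simeq|I\oplus\Sigma^{-1}I'|$, since homology detects equivalences. Otherwise, the first stage of an Adams resolution is a fibre sequence $X\to|I\oplus\Sigma^{-1}I'|\to X'$. Here the homology of $X'$ has injective dimension at most $k-1$, so $X'\simeq|N'|$ by induction. By \eqref{eq:range}, the cofibre of
\[
\map_\K(I\oplus\Sigma^{-1}I',N')\to\map(|I\oplus\Sigma^{-1}I'|,X')
\]
has vanishing $\pi_0$. So the second map in the fibre sequence lifts to $\K$. Let $N$ be the fibre of a lift.
\end{proof}

\subsection*{Step 3: the symmetric monoidal equivalence}
Put $u=4g$, so that $m\geq12u+1$. Let $N_1,\dots,N_k,N\in\K_u(\I)$ with $0\leq k\leq3$. For $2u\leq c\leq4u$, Lemma~\ref{lem:maps} gives bijections
\[
\Bigl[\bigotimes_i|N_i|_{\mathrm{top}},|N|_{\mathrm{top}}\Bigr]\xleftarrow{\ \cong\ }\Bigl[\Theta^c\otimes\bigotimes_iN_i,N\Bigr]\xrightarrow{\ \cong\ }\Bigl[\bigotimes_i|N_i|_{\mathrm{alg}},|N|_{\mathrm{alg}}\Bigr].
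\]
Precomposing with $\beta$ shows that the resulting bijection between the outer terms is independent of $c$. It preserves identities and commutes with permutations of the $N_i$.

It also preserves substitution of one map into an input of another, provided that the result has at most three inputs. To see this, represent both maps with $c=2u$. Their composite in $\K$ has $c=4u$, and it realizes to the composite on each side.

The case $k=1$ and Lemma~\ref{lem:objects} give an additive equivalence
\[
\Xi\colon h\C\to h\Dsf(d\A),\qquad\Xi|N|_{\mathrm{top}}=|N|_{\mathrm{alg}}.
\]
By the Yoneda lemma, the cases $k=0$ and $k=2$ give natural isomorphisms $\one\cong\Xi\one$ and $\Xi X\otimes\Xi Y\cong\Xi(X\otimes Y)$. The unit, symmetry and associativity conditions are equations between maps with at most three inputs. They follow from the compatibilities just proved. Hence $\Xi$ is symmetric monoidal.

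\subsection*{Step 4: triangles}
For $N\in\K_{u-1}(\I)$, the identifications $|\Sigma N|\simeq\Sigma|N|$ give an isomorphism $\Xi\Sigma|N|_{\mathrm{top}}\cong\Sigma\Xi|N|_{\mathrm{top}}$. It is natural, because representatives of maps can be suspended in $\K$.

By Lemmas~\ref{lem:objects} and~\ref{lem:maps}, every map in $h\C$ is isomorphic to the realization of a map $f\colon\Theta^g\otimes N\to N'$, with $N,N'\in\K_g(\I)$. All four terms of the cofibre triangle of $f$ lie in $\K_{3g+1}(\I)\subseteq\K_u(\I)$. Both realizations of this triangle are distinguished, and $\Xi$ carries the first to the second. Thus $\Xi$ is exact, and Theorem~\ref{thm:main} is proved.\qed

\begin{cor}
Under Hypothesis~\ref{hyp}, the categories $\C$ and $\Dsf(d\A)$ have isomorphic Picard groups, homeomorphic Balmer spectra of compact objects, and equivalent categories of homotopy commutative rings.
\end{cor}

\begin{proof}
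All three are invariants of the tensor-triangulated homotopy category.
\end{proof}

\subsection{Passage to the limit}
We now let $p$ vary, and indicate it by a subscript. Ultraproducts are formed in large $\infty$-categories. The integer $g$ is fixed, whereas $m$ tends to infinity with $p$ by \eqref{eq:e}.

\begin{thm}\label{thm:ultra}
For every non-principal ultrafilter $\mathcal U$ on the primes, there is an equivalence of symmetric monoidal stable $\infty$-categories
\[
\prod\nolimits_{\mathcal U}\C_p\simeq\prod\nolimits_{\mathcal U}\Dsf(d\A_p).
\]
\end{thm}

\begin{proof}
Let $\K_{\mathcal U}\subseteq\prod_{\mathcal U}\K_p$ consist of the sequences of bounded amplitude. It is a stable symmetric monoidal subcategory. Both realizations of $\K_{\mathcal U}$ are essentially surjective, by Lemma~\ref{lem:objects}.

They also have the same kernel. Indeed, take a sequence $(M_p)$ of bounded amplitude and fix a sufficiently large $c$. For almost all $p$, Lemma~\ref{lem:maps} shows that $|M_p|\simeq0$ if and only if
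\[
[\Theta^c\otimes M_p,I]=[\Theta^c\otimes M_p,\Sigma I]=0\quad\text{for all }I\in\I_p.
\]
This condition does not involve the choice of realization. The common kernel $\mathscr Z$ is a tensor ideal, so we obtain exact symmetric monoidal functors
\[
\prod\nolimits_{\mathcal U}\C_p\longleftarrow\K_{\mathcal U}/\mathscr Z\longrightarrow\prod\nolimits_{\mathcal U}\Dsf(d\A_p).
\]
Both are essentially surjective and have zero kernel.

Let $M\in\K_{\mathcal U}$, and let $N$ be a sequence of objects of $\K_g(\I_p)$. By Lemma~\ref{lem:maps}, every map $|M|\to|N|$ is the realization of a diagram
\[
M\xleftarrow{\ \beta^c\ }\Theta^c\otimes M\longrightarrow N.
\]
The first map is invertible in the quotient. Applying this to an equivalence $|M|\simeq|N|$ shows that every object of the quotient is equivalent to such an $N$. Hence both functors are full on homotopy categories. A full exact functor of triangulated categories with zero kernel is faithful. So both functors are equivalences on homotopy categories, and therefore equivalences of stable $\infty$-categories.
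\end{proof}

\end{document}
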